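\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\ch}{ch}

\title[The degree of Toda systems of arbitrary rank]
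{The degree of Toda systems of arbitrary rank and the Weyl--Kac character formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the Leray--Schauder degree of the mean field Toda system of any
symmetrizable generalized Cartan matrix, on any compact surface, with arbitrary
singular sources and for all noncritical parameters. The generating series is a
power of the Weyl--Kac denominator times one Weyl--Kac numerator for each
source. Complete formulas were previously known for the scalar equation and for
$SU(3)$. The result covers $SU(n+1)$, all other simple Lie algebras, the affine
systems, and the sinh-Gordon and Tzitz\'eica equations. We also prove the
required mass quantization in this generality. The degree is computed by
cutting the surface along closed curves.
\end{abstract}
\maketitle

\section{Introduction}

Let $A=(a_{ij})$ be a symmetrizable generalized Cartan matrix of size $n$. Thus
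$a_{ii}=2$, $a_{ij}\in\Z_{\le0}$ for $i\ne j$, and
$\kappa_ia_{ij}=\kappa_ja_{ji}$ for some fixed numbers $\kappa_i>0$. For
vectors in $\R^n$, the relations $\le$ and $<$ are meant in every coordinate.
We write $|m|=\sum_i|m_i|$ and $\one=(1,\dots,1)$.

Let $M$ be a smooth compact connected Riemannian surface, not necessarily
orientable, and let $S$ be a finite set of interior points. Each $p\in S$ has a
strength $\gamma_p\in(-1,\infty)^n$, and we put $\mu_p=\gamma_p+\one$. The
weights $h_1,\dots,h_n$ are such that
\begin{equation}\label{eq:weights}
 \log h_i-2\sum_{p\in S}\gamma_{p,i}\log\dist(\cdot,p)
 \quad\text{is Lipschitz on }M.
\end{equation}
For $\rho\in(0,\infty)^n$ and $M$ closed, the Toda system is
\begin{equation}\label{eq:toda}
 -\Delta u_i=\sum_{j=1}^na_{ij}\rho_j
 \left(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-\frac1{|M|}\right),
 \qquad\int_Mu_i=0,\qquad 1\le i\le n.
\end{equation}
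If $\partial M\ne\varnothing$, we omit the term $1/|M|$ and replace
$\int_Mu_i=0$ by $u_i|_{\partial M}=0$. Inverting $-\Delta$ turns
\eqref{eq:toda} into a fixed point equation for a compact map of $C(M)^n$. When
the solutions are bounded, $d(\rho)$ denotes its Leray--Schauder degree on a
large ball. The degree computed in $H^1$ is the same
(Section~\ref{sec:series}).

\subsection{Previous results}
For $n=1$, the study of $d(\rho)$ was begun by Li \cite{Li} and completed by
Chen and Lin \cite{CL03,CL15}. In rank two, the degree was computed in
restricted parameter ranges in \cite{LLWY,LLYZ,LLY}, and for the sinh-Gordon
equation in \cite{JWY}. Lee, Li, Wei, Yang and Zhang \cite{LLWYZ1} then proved
that the degrees of the regular $SU(3)$ system on a closed oriented surface have
the generating function
\begin{equation}\label{eq:su3}
 (1-x_1)^{\chi-1}(1-x_2)^{\chi-1}(1-x_1x_2)^{\chi},\qquad\chi=\chi(M).
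\end{equation}
In \cite{LLWYZ2} they extended this to $SU(3)$ with arbitrary singular sources.
Hu, Wang and Zhang \cite{HWZ} treated the singular $SU(3)$ system with Neumann
conditions, which we do not consider here. To our knowledge, no complete formula
was known for any indecomposable $A$ other than $A_1$ and $A_2$.

The definition of the degree requires quantization of blow-up masses, which goes
back to \cite{BM,LS}. With variable coefficients it was proved in rank two by
Lin, Wei, Yang and Zhang \cite{LWYZ}, and for types $A_n,B_n,C_n,G_2$ by Lin,
Yang and Zhong \cite{LYZ}. Several affine types are treated in
\cite{JWYZ,CWYZ,CNY}. Nie \cite{Nie} determined the local masses exactly for all
finite types, but only for constant coefficients.

\subsection{New results}
Let $\alpha_i$, $\alpha_i^\vee$ and $W$ be the simple roots, the simple coroots
and the Weyl group of the Kac--Moody algebra $\mathfrak g(A)$, with
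$a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. We identify $m\in\R^n$ with
$\sum_im_i\alpha_i$. For $\mu\in(0,\infty)^n$ put
\begin{equation}\label{eq:nu}
 \nu(m)=\mu-Am,\qquad
 P(m)=\sum_i\kappa_im_i\bigl(\mu_i+\nu_i(m)\bigr),\qquad
 s_i\cdot m=m+\nu_i(m)\alpha_i .
\end{equation}
We add a subscript $\mu$ when necessary. Regard $\mu$ as a weight with
$\langle\mu,\alpha_i^\vee\rangle=\mu_i$. Then the last formula defines the
affine action $w\cdot m=\mu-w(\mu-m)$ of $W$, whose linear part preserves
$\Z^n$. The points $w\cdot0$ are distinct and lie in $\sum_j\mu_j\N_0^n$
\cite[Proposition~3.12]{Kac}.

Call a subset of $\R^n$ \emph{locally finite} if its bounded subsets are finite.
We work in the ring of formal series $\sum c(m)x^m$, with
$x^m=\prod_ix_i^{m_i}$, whose support is a locally finite subset of
$[0,\infty)^n$. Set
\[
 N_\mu(x)=\sum_{w\in W}\sgn(w)\,x^{w\cdot_\mu0},\qquad
 R(x)=N_{\one}(x)=\prod_{\alpha>0}(1-x^\alpha)^{\mult\alpha}.
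\]
The product runs over the positive roots, and the last equality is the Weyl--Kac
denominator identity \cite[\S10.4]{Kac}.

Let $\cL_\mu\subset[0,\infty)^n$ consist of $0$ and all local blow-up masses, in
units of $4\pi$, at a source of strength $\mu-\one$. The precise meaning is in
Definition~\ref{def:local}. It covers the usual setting of bounded masses,
bounded boundary oscillation, and coefficients with uniformly Lipschitz
logarithms.

\begin{theorem}[Quantization]\label{thm:quant}
The set $\cL_\mu$ is locally finite. Every $\sigma\in\cL_\mu$ satisfies
$P_\mu(\sigma)=0$ and $\sigma\in W\cdot_\mu0+\Z^n$. In particular,
$\cL_\mu\subset\N_0^n$ if $\mu\in\N^n$.
\end{theorem}

Put $\Lambda=\N_0^n+\sum_{p\in S}\cL_{\mu_p}$, a locally finite set. Call
$r\in(0,\infty)^n$ \emph{noncritical} if every $m\in\Lambda$ with $m\le r$
satisfies $m<r$. The critical vectors lie locally in finitely many hyperplanes
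$r_i=\text{const}$. An explicit sufficient condition for $r$ to be noncritical
is
\[
 r_i\notin\Z+\sum_{p\in S}\{(w\cdot_{\mu_p}0)_i:w\in W\}
 \qquad\text{for every }i.
\]

\begin{theorem}[Degree formula]\label{thm:main}
Let $\rho/4\pi$ be noncritical. Then the solutions of \eqref{eq:toda} are
bounded in $C(M)^n$, and
\begin{equation}\label{eq:main}
 d(\rho)=\sum_{4\pi m<\rho}c(m),\qquad\text{where}\qquad
 \sum_mc(m)x^m=R(x)^{\chi(M)-|S|}\prod_{p\in S}N_{\mu_p}(x).
\end{equation}
\end{theorem}

As in \cite{LLWYZ2}, approximation of $\rho$ from below extends \eqref{eq:main}
to every $\rho$ near which the solutions are uniformly bounded. For $A=A_2$ we
recover the formulas of \cite{LLWYZ1,LLWYZ2}.

For $\gamma\in\N_0^n$, let $L(\gamma)$ be the irreducible module of highest
weight $\gamma$, where $\langle\gamma,\alpha_i^\vee\rangle=\gamma_i$. Put
$\ch_\gamma(x)=\sum_m\dim L(\gamma)_{\gamma-m}\,x^m$.

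\begin{corollary}\label{cor:int}
Suppose that all $\gamma_p\in\N_0^n$, where $S$ may be empty. For $k\in\N_0^n$
the degree has a constant value $d_k$ on $\prod_i(4\pi k_i,4\pi(k_i+1))$, and
\[
 \sum_kd_kx^k=
 \frac{\prod_{\alpha>0}(1-x^\alpha)^{\chi(M)\mult\alpha}}{\prod_i(1-x_i)}
 \prod_{p\in S}\ch_{\gamma_p}(x).
\]
If $\chi(M)\le0$, then $d_k\ge1$, so \eqref{eq:toda} has a solution whenever no
$\rho_i$ lies in $4\pi\N$.
\end{corollary}

For $SU(3)$ on closed surfaces, the existence statement is due to \cite{BJMR}.
For the regular $SU(n+1)$ system the generating function is
\[
 \prod_{i=1}^n(1-x_i)^{-1}
 \prod_{1\le i\le j\le n}(1-x_ix_{i+1}\cdots x_j)^{\chi(M)},
\]
which is \eqref{eq:su3} when $n=2$. For $n=2$ and $a_{12}=a_{21}=-2$, the fixed
point map takes values in $\{u_2=-u_1\}$. So the theorem gives the degree of the
sinh-Gordon mean field equation, with
$R=\sum_{l\in\Z}(-1)^lx_1^{l(l+1)/2}x_2^{l(l-1)/2}$. The choice $a_{12}=-4$,
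$a_{21}=-1$ gives the Tzitz\'eica equation in the same way.

\begin{corollary}\label{cor:torus}
Let $A$ be the Cartan matrix of $SU(N)$, let $M$ be a flat torus, and let all
$\gamma_p\in\N_0^{N-1}$. If $\sum_{p,j}j\gamma_{p,j}$ is coprime to $N$, then
the system
\[
 \Delta v_i+\sum_ja_{ij}e^{v_j}=4\pi\sum_p\gamma_{p,i}\delta_p,
\]
written in the form \eqref{eq:toda}, has degree
$\frac1N\prod_p\dim L(\gamma_p)$.
\end{corollary}

\subsection{Method}
We do not construct bubbling solutions, and we use no earlier degree formula or
quantization theorem. The degrees of a surface $\Sigma$ form a series
$\cZ_\Sigma$ that is multiplicative under disjoint unions. The main step is that
$\cZ_\Sigma$ does not change when $\Sigma$ is cut along a closed curve. To prove
this, we add a nonvariational term that prevents concentration on the curve.
This reduces the problem to a disc with one source, where a second such term
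forces all solutions to be radial.

Several ingredients are borrowed. For $SU(3)$, the description of degree
differences by a problem with small fixed normalizing constants, and a resulting
product formula, appear in \cite{HWZ}. Monodromy was used for quantization in
\cite{LWYZ,LYZ}. The flat unitary connection of a Toda solution is classical;
see \cite{SWX} for a recent account. The symmetrized Pohozaev identity is used as
in \cite{OS}. Perturbing along a circle action is an idea from equivariant degree
theory; compare \cite{Da}. The last step on the disc follows Kac's proof of the
character formula \cite[\S10.4]{Kac}.

\section{Quantization}\label{sec:quant}

Fix $\mu\in(0,\infty)^n$. Write $B_t(b)$ for the open disc in $\C$ of centre $b$
and radius $t$, and $B_t=B_t(0)$. For a finite nonnegative measure $\eta$ on
$\C$ put
\[
 U\eta(z)=-2\int\log\frac{|z-z'|}{1+|z'|}\,d\eta(z').
\]
Then $-\Delta U\eta=4\pi\eta$ and $\|U\eta\|_{L^1(B_t)}\le C_t\,\eta(\C)$. For a
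vector $\eta=(\eta_1,\dots,\eta_n)$ of such measures we write
$|\eta|=\sum_i\eta_i$.

\begin{definition}\label{def:local}
The vector $\eta$ is a \emph{$\mu$-solution} on a domain $\Omega\subset\C$ if,
on $\Omega$, every $U\eta_j$ is continuous and every $\eta_i$ has a density
$f_i$ that is either identically zero or of the form
\begin{equation}\label{eq:local}
 f_i=|z|^{2\mu_i-2}\exp\Bigl(\sum_ja_{ij}U\eta_j+\psi_i\Bigr),
 \qquad\psi_i\text{ Lipschitz}.
\end{equation}
A \emph{$\mu$-sequence} is a vaguely convergent sequence $\eta^k\to\eta$ of
$\mu$-solutions on a fixed disc centred at $0$, with all components of the form
\eqref{eq:local} and with $|\eta^k|(\C)+\|\nabla\psi^k\|_\infty$ bounded. The
set $\cL_\mu$ consists of $0$ and the vectors $\eta\{0\}$ arising from
$\mu$-sequences.
\end{definition}

Under a translation or dilation of the coordinate, $U\eta_j$ changes only by an
additive constant. Hence dilations preserve $\mu$-solutions, and translations
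preserve $\one$-solutions. On a disc whose closure avoids $0$, a $\mu$-solution
is a $\one$-solution.

\subsection{Basic estimates}
The first lemma is the estimate of Brezis and Merle \cite{BM}. Put
$a_*=2\max|a_{ij}|$.

\begin{lemma}\label{lem:BM}
There is $\eps_\mu\in(0,1)$, depending only on $A$ and $\mu$, such that the
following hold with $C=C(A,\mu,L)$.
\begin{enumerate}
\item[(a)] Let $f_i\ge0$ on $B_1$ with $\int_{B_1}|f|\le\eps_\mu$, and put
$V(z)=\int_{B_1}\log\frac2{|z-z'|}\,|f(z')|\,dz'$. If
$f_i\le L|z|^{2\mu_i-2}e^{a_*V}$ on $B_{1/2}$ for all $i$, then $V\le C$ on
$B_{1/4}$.
\item[(b)] Let $\eta$ be a $\mu$-solution on $B_1$ with
$|\eta|(\C)+\|\nabla\psi\|_\infty\le L$. Then $\psi_i\le C$. If also
$|\eta|(B_1)\le\eps_\mu$, then $f_i\le C|z|^{2\mu_i-2}$ on $B_{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $1<q<q_1<\infty$ with all $|z|^{2\mu_i-2}\in L^{q_1}(B_1)$. Put
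$1/q_2=1/q-1/q_1$ and $\eps_\mu=1/(a_*q_2)$. Jensen's inequality gives
\[
 e^{a_*q_2V(z)}\le\int_{B_1}\frac2{|z-z'|}\,\frac{|f(z')|}{\|f\|_1}\,dz'.
\]
So $e^{a_*V}$ is bounded in $L^{q_2}(B_1)$, and $f$ is bounded in
$L^q(B_{1/2})$. H\"older's inequality now bounds $V$ on $B_{1/4}$.

(b) By Jensen's inequality, the mean of $\log f_i$ on $B_1$ is bounded above.
Hence so is the mean of $\psi_i$, and therefore $\psi_i$ itself. Since
$|\sum_ja_{ij}U\eta_j|\le a_*V+C$ on $B_{1/2}$, part (a) applies.
\end{proof}

In this section $\eps_0=\min(\eps_\mu,\eps_\one)$.

\begin{lemma}\label{lem:limit}
Let $\eta^k\to\eta$ be a $\mu$-sequence on a disc $B$. The atoms of $|\eta|$ in
$B$ have mass at least $\eps_0$, so they form a finite set $Y$. Moreover, $\eta$
is a $\mu$-solution on $B\setminus Y$. Along a subsequence, for each $i$, either
$\psi_i^k\to-\infty$ and $f_i\equiv0$, or $\psi_i^k\to\psi_i$ uniformly and
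\eqref{eq:local} holds.
\end{lemma}

\begin{proof}
The alternative for $\psi_i^k$ follows from the upper bound in
Lemma~\ref{lem:BM}(b) and the Arzel\`a--Ascoli theorem. If $|\eta|\{b\}<\eps_0$,
then Lemma~\ref{lem:BM}(b), on a small disc about $b$, bounds $f^k$ in $L^q$
near $b$ for some $q>1$. So $b$ is not an atom. Also $U\eta_j^k\to U\eta_j$
uniformly near $b$. Indeed, the kernel tends to zero as $z'\to\infty$, and its
singularity is controlled by H\"older's inequality. Now pass to the limit in
\eqref{eq:local}.
\end{proof}

Put $\cA_t=\{t/4<|z|<4t\}$. If $f_i\not\equiv0$, let $v_i(t)$ be the mean of
$\log(|z|^2f_i)$ over the circle $|z|=t$.

\begin{lemma}\label{lem:annulus}
Let $\eta$ be a $\mu$-solution on $\Omega$ with $f_i\not\equiv0$.
\begin{enumerate}
\item[(a)] For almost every $t$ with $\partial B_t\subset\Omega$, we have
$|tv_i'(t)-2\nu_i(\eta(B_t))|\le t\|\nabla\psi_i\|_\infty$.
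\item[(b)] Suppose that $\cA_t\subset\Omega$, $|\eta|(\cA_t)\le\eps_0$ and
$|\eta|(\C)+t\|\nabla\psi\|_\infty\le L$. Then
$|z|^2f_i(z)\le Ce^{v_i(t)}\le C'\eta_i(\cA_t)$ for $|z|=t$, where $C,C'$ depend
only on $A,\mu,L$.
\item[(c)] If $\Omega$ contains a punctured neighbourhood of $0$, then
$\nu_i(\eta\{0\})\ge0$. If $\Omega$ contains a neighbourhood of $\infty$ and
$\psi_i$ is constant, then $\nu_i(\eta(\C))\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The mean of $\log|z-z'|$ over $|z|=t$ is $\log\max(t,|z'|)$. Use this in
\eqref{eq:local} and differentiate.

(b) For $t/2\le|b|\le2t$, rescale $B_{t/4}(b)$ to the unit disc and apply
Lemma~\ref{lem:BM}(b) with $\mu=\one$. The rescaled densities are bounded on
$B_{1/4}$, so the gradients of their potentials are bounded on $B_{1/8}$. Thus
$|\nabla\log f_i|\le C/t$ on $\{t/2\le|z|\le2t\}$. This gives both inequalities.

(c) Jensen's inequality gives $2\pi\int e^{v_i(t)}\,dt/t\le\eta_i(\C)$. If
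either assertion failed, then (a) would give $v_i\to+\infty$ at the
corresponding end, and the integral would diverge.
\end{proof}

\begin{lemma}\label{lem:poho}
Let $\eta$ be a $\mu$-solution on $B_{3t}$ with $|\eta|(\C)\le L$. For $T\ge4$,
\[
 |P(\eta(B_t))|\le C(A,\mu,L)
 \bigl(|\eta|(B_{Tt}\setminus B_t)+T^{-1}+t\|\nabla\psi\|_\infty\bigr).
\]
In particular, $P=0$ on $\cL_\mu$.
\end{lemma}

\begin{proof}
Let $X(z)=\zeta(|z|/t)z$, where $\zeta$ is a fixed cutoff equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$. Since $f_j=O(|z|^{2\mu_j-2})$, the function
$|z|\int|z-z'|^{-1}d\eta_j(z')$ is bounded on $B_{2t}$. This justifies the
identity $\int\dv(f_iX)=0$ and the use of Fubini's theorem. Multiply that
identity by $\kappa_i$, sum, and symmetrize:
\[
 \sum_i\kappa_i\int\bigl(\dv X+(2\mu_i-2)\zeta+X\cdot\nabla\psi_i\bigr)d\eta_i
 =\sum_{i,j}\kappa_ia_{ij}\iint
 \frac{(X(z)-X(z'))\cdot(z-z')}{|z-z'|^2}\,d\eta_i(z)\,d\eta_j(z').
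\]
On $B_t$ the left integrand is $2\mu_i+O(t\|\nabla\psi\|_\infty)$. The kernel on
the right is bounded independently of $t$. It equals $1$ on $B_t\times B_t$,
vanishes if both points are outside $B_{2t}$, and is $O(1/T)$ if one point is in
$B_t$ and the other is outside $B_{Tt}$. The estimate follows. For the last
assertion, apply it to a $\mu$-sequence and let $k\to\infty$, $t\to0$,
$T\to\infty$ in this order.
\end{proof}

The next lemma shows that only submatrices of finite type take part in bubbling.
We shall use the identity
\begin{equation}\label{eq:expand}
 P(m+\tau)=P(m)+2\sum_i\kappa_i\tau_i\nu_i(m)
 -\sum_{i,j}\kappa_ia_{ij}\tau_i\tau_j .
\end{equation}

\begin{lemma}\label{lem:alg}
Let $\sigma\in[0,\infty)^n$.
\begin{enumerate}
\item[(a)] If $\nu_i(\sigma)\le0$ for all $i\in J$, then
$(\kappa_ia_{ij})_{i,j\in J}$ is positive definite.
\item[(b)] If $P(\sigma')=P(\sigma)$, and $\sigma_i'=\sigma_i$ whenever
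$\nu_i(\sigma)\ne0$, then $\sigma'=\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in J$ we have $\sum_{j\in J}a_{ij}\sigma_j\ge(A\sigma)_i\ge\mu_i>0$.
Hence $\sigma_i>0$, and the symmetric matrix
$(\sigma_i\kappa_ia_{ij}\sigma_j)_{i,j\in J}$ is strictly diagonally dominant
with positive diagonal. This proves (a). For (b), apply \eqref{eq:expand} with
$m=\sigma$ and $\tau=\sigma'-\sigma$, and use (a) with
$J=\{i:\nu_i(\sigma)=0\}$.
\end{proof}

\subsection{Entire configurations}
An \emph{entire configuration} is a $\mu$-solution $\xi$ on $\C\setminus Y$,
with $Y\ni0$ finite, for which the functions $\psi_i$ are constant. It may have
atoms in $Y$.

\begin{lemma}\label{lem:rescale}
Let $0\ne\sigma\in\cL_\mu$. There is an entire configuration $\xi$ with
\[
 \xi(\C)=\sigma,\qquad\xi\{0\}\in\cL_\mu\setminus\{\sigma\},\qquad
 \xi\{b\}\in\cL_\one\quad(b\ne0).
\]
If $\mu=\one$, we may also require $\xi\{b\}\ne\sigma$ for all $b$.
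\end{lemma}

\begin{proof}
Let $\eta^k\to\eta$ be a $\mu$-sequence on $B$ with $\eta\{0\}=\sigma$. Choose
$\eps>0$ such that $2\eps<\min(\eps_0,|\sigma|)$, and such that
$(3a_*+1)\eps\le|\nu_i(\sigma)|$ whenever $\nu_i(\sigma)\ne0$. Then choose
$\delta>0$ with
\[
 \overline B_{8\delta}\subset B,\qquad
 |\eta|(\overline B_{8\delta}\setminus\{0\})<\eps,\qquad
 8\delta\|\nabla\psi^k\|_\infty\le\eps .
\]
Let $Q_k(t)=\max_b|\eta^k|(B_t(b))$, where $b$ ranges over $\overline B_\delta$
if $\mu=\one$, and $b=0$ otherwise. This function is continuous on $[0,\delta]$
and vanishes at $0$. Also $\liminf_kQ_k(t)\ge|\sigma|$ for each $t>0$. So for
large $k$ there are $t_k\to0$ and maximizers $b_k$ with
\[
 |\eta^k|(B_{t_k}(b_k))=Q_k(t_k)=|\sigma|-\eps .
\]
Since $|\sigma|-\eps>\eps$, we have $b_k\to0$.

Let $\xi^k$ be the image of $\eta^k$ under $z\mapsto(z-b_k)/t_k$, and pass to a
vague limit $\xi$. On every fixed disc centred at $0$, this is eventually a
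$\mu$-sequence whose functions $\psi_i^k$ have gradients tending to zero. By
Lemma~\ref{lem:limit}, $\xi$ is an entire configuration. By definition,
$\xi\{0\}\in\cL_\mu$ and $\xi\{b\}\in\cL_\one$ for $b\ne0$. The choice of $t_k$
gives $|\xi|(B_1(b))\le|\sigma|-\eps$ for $b=0$, and for all $b$ if $\mu=\one$.

It remains to show that $\sigma'=\xi(\C)$ equals $\sigma$. Apply
Lemma~\ref{lem:poho} to $\xi^k$ and let $k\to\infty$, $t\to\infty$,
$T\to\infty$. This gives $P(\sigma')=0=P(\sigma)$.

Translate $\eta^k$ so that $b_k=0$; its limit is still $\eta$. For large $k$ we
have $|\eta^k(B_{4\delta})-\sigma|\le\eps$. Hence
\[
 |\eta^k|(B_{4\delta}\setminus B_{t_k})\le2\eps,\qquad
 |\eta^k(B_s)-\sigma|\le3\eps\quad(t_k\le s\le4\delta).
\]
Suppose that $\nu_i(\sigma)\ne0$. By Lemma~\ref{lem:annulus}(a), $s(v_i^k)'(s)$
has constant sign and absolute value at least $|\nu_i(\sigma)|$ on this
interval. For $T\ge4$, $0<t\le\delta$ and large $k$,
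Lemma~\ref{lem:annulus}(b) therefore gives
\[
 \eta_i^k(B_t\setminus B_{Tt_k})
 \le C\int_{Tt_k}^te^{v_i^k(s)}\frac{ds}s
 \le C\bigl(e^{v_i^k(Tt_k)}+e^{v_i^k(t)}\bigr)
 \le C\bigl(\xi_i^k(\cA_T)+\eta_i^k(\cA_t)\bigr),
\]
with constants independent of $k,t,T$. Let $k\to\infty$, and then $T\to\infty$
and $t\to0$. The left side tends to $\sigma_i-\sigma_i'$ and the right side
tends to $0$. So $\sigma_i'=\sigma_i$, and Lemma~\ref{lem:alg}(b) gives
$\sigma'=\sigma$.
\end{proof}

Let $W_J$ be the subgroup of $W$ generated by the $s_j$ with $j\in J$.

\begin{lemma}\label{lem:holonomy}
Let $\xi$ be an entire configuration with $\xi\{b\}\in\Z^n$ for all $b\ne0$.
Then $\xi(\C)\in W_J\cdot\xi\{0\}+\Z^n$ for some $J$ such that $W_J$ is finite.
\end{lemma}

\begin{proof}
Put $\sigma=\xi(\C)$, $\sigma'=\xi\{0\}$, $J=\{i:f_i\not\equiv0\}$ and
$\tau=\int f\in\R^J\subset\R^n$. Then $\sigma\in\sigma'+\tau+\Z^n$, so we may
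assume $J\ne\varnothing$. By Lemmas~\ref{lem:annulus}(c) and \ref{lem:alg}(a),
$A_J=(a_{ij})_{i,j\in J}$ is a Cartan matrix of finite type. In particular,
$W_J$ is finite.

Take the complex semisimple Lie algebra with Chevalley generators
$E_j,F_j,H_j$, $j\in J$, such that
\[
 [H_j,E_i]=a_{ij}E_i,\qquad[H_j,F_i]=-a_{ij}F_i,\qquad[E_i,F_j]=\delta_{ij}H_i .
\]
Its compact form is generated by $\mathrm iH_j$, $E_j-F_j$ and
$\mathrm i(E_j+F_j)$. Let $G$ be the corresponding compact simply connected
group. For $c\in\R^J$ put $H(c)=\sum_jc_jH_j$ and
$\mathbf e(c)=\exp(2\pi\mathrm iH(c))\in G$. We use two standard facts
\cite[Chapters IV and V]{BtD}:
\begin{itemize}
\item $\mathbf e(c)$ is central if $A_Jc\in\Z^J$;
\item $\mathbf e(c)$ and $\mathbf e(c')$ are conjugate if and only if
$c'\in W_Jc+\Z^J$, for the linear action $s_ic=c-(A_Jc)_i\alpha_i$.
\end{itemize}

\emph{A flat connection.} On $\C\setminus Y$ the $f_j$ are smooth by elliptic
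regularity. Put $g_j=\sqrt{\pi f_j}$ and
$\Theta=H\bigl(A_J^{-1}(\log f_j)_{j\in J}\bigr)$. By \eqref{eq:local},
$\Theta_{z\bar z}=-\sum_jg_j^2H_j$. Define
$\omega=\omega'dz+\omega''d\bar z$ by
\[
 \omega'=\tfrac12\Theta_z+\sum_jg_jE_j,\qquad
 \omega''=-\tfrac12\Theta_{\bar z}-\sum_jg_jF_j .
\]
This form takes values in the Lie algebra of $G$, and
\begin{align*}
 \partial_z\omega''-\partial_{\bar z}\omega'
 &=-\Theta_{z\bar z}-\sum_j(g_{j,z}F_j+g_{j,\bar z}E_j),\\
 [\omega',\omega'']&=\sum_j(g_{j,z}F_j+g_{j,\bar z}E_j-g_j^2H_j).
\end{align*}
The two lines add up to zero, so $\omega$ is flat.

\emph{Local holonomies.} Let $b\in Y$ and $t=|z-b|\to0$. By
Lemma~\ref{lem:annulus}(b), applied about $b$, we have $t^2f_j\to0$ uniformly.
In the formula
\[
 t\partial_tU\xi_j(z)=-2\int\frac{(z-b)\cdot(z-z')}{|z-z'|^2}\,d\xi_j(z'),
\]
the part $|z'-z|<t/2$ therefore tends to zero. On the rest, the integrand is
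bounded by $2$, equals $1$ at $z'=b$, and tends to $0$ at every other $z'$. So
$t\partial_tU\xi_j\to-2\xi_j\{b\}$ uniformly in the angle. As $t=|z|\to\infty$,
the same argument gives $t^2f_j\to0$ and $t\partial_tU\xi_j\to-2\sigma_j$. Thus
$t\partial_t(\log f_j)_{j\in J}\to2\beta_b$ at each $b\in Y\cup\{\infty\}$,
where
\[
 \beta_0=(\nu(\sigma')-\one)_J,\qquad
 \beta_b=-(A\xi\{b\})_J\in\Z^J\quad(b\in Y\setminus\{0\}),\qquad
 \beta_\infty=\sum_{b\in Y}\beta_b-A_J\tau .
\]
On the corresponding circles,
\[
 \omega(\partial_\theta)=\tfrac{\mathrm i}2t\partial_t\Theta+o(1)
 \longrightarrow\mathrm iH(A_J^{-1}\beta_b).
\]
So the counterclockwise holonomy, defined by $dg=g\omega$, tends to
$\mathbf e(A_J^{-1}\beta_b)$. Its conjugacy class is independent of $t$ by
flatness, and it is closed because $G$ is compact. Hence the holonomy is
conjugate to $\mathbf e(A_J^{-1}\beta_b)$.

\emph{Conclusion.} The holonomy of a large circle is a product of conjugates of
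the local holonomies, and those at $b\ne0$ are central. Cancel these central
factors and multiply by the central element $\mathbf e(A_J^{-1}\one)$. With
$c_0=A_J^{-1}\nu(\sigma')_J$, we find that $\mathbf e(c_0-\tau)$ is conjugate to
$\mathbf e(c_0)$. Thus $c_0-\tau\in W_Jc_0+\Z^J$. The map
$c\mapsto\sigma'+c_0-c$ carries the linear action of $W_J$ to the action
\eqref{eq:nu}, since $\nu_i(\sigma'+c_0-c)=(A_Jc)_i$ for $i\in J$. Hence
$\sigma'+\tau\in W_J\cdot\sigma'+\Z^J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
We already know that $P=0$ on $\cL_\mu$. For distinct
$\sigma',\sigma\in\cL_\mu$, write $\sigma'\prec\sigma$ if there is an entire
configuration with $\xi\{0\}=\sigma'$, $\xi(\C)=\sigma$ and all other atoms in
$\cL_\one$. This implies $\sigma'\le\sigma$.

\emph{Step 1: there is no bounded infinite chain
$\sigma^1\prec\sigma^2\prec\cdots$ or $\sigma^1\succ\sigma^2\succ\cdots$.} Such
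a chain converges monotonically to some $\sigma^*\ge0$ with $P(\sigma^*)=0$.
Consider a link $\sigma'\prec\sigma$ far along the chain. Then
$|\sigma-\sigma'|<\eps_\one$. Nonzero elements of $\cL_\one$ have norm at least
$\eps_\one$, so the configuration has no atom outside $0$. If
$\sigma_i\ne\sigma_i'$, it follows that $f_i\not\equiv0$, and
Lemma~\ref{lem:annulus}(c) gives $\nu_i(\sigma)\le0\le\nu_i(\sigma')$. Far along
the chain this is impossible if $\nu_i(\sigma^*)\ne0$. So for large $l$ we have
$\sigma_i^l=\sigma_i^*$ for all such $i$. Lemma~\ref{lem:alg}(b) gives
$\sigma^l=\sigma^*$ for all large $l$, a contradiction.

\emph{Step 2: $\cL_\one\subset\Z^n$.} Let $\mu=\one$, so that the action
\eqref{eq:nu} preserves $\Z^n$. Suppose that $\sigma\in\cL_\one\setminus\Z^n$,
and take $\xi$ from Lemma~\ref{lem:rescale}. By Lemma~\ref{lem:holonomy}, some
atom $\sigma'$ of $\xi$ is not in $\Z^n$. Translating this atom to $0$ shows
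that $\sigma'\prec\sigma$. Iteration gives an infinite descending chain,
contrary to Step~1.

\emph{Step 3: general $\mu$.} By Lemma~\ref{lem:rescale}, we can choose for each
nonzero $\sigma\in\cL_\mu$ a parent $\sigma'\prec\sigma$. By Step~1, this makes
$\cL_\mu$ a tree rooted at $0$. By Step~2 and Lemma~\ref{lem:holonomy},
$\sigma\in W_J\cdot\sigma'+\Z^n$ with $W_J$ finite. Induction along the tree
gives $\sigma\in W\cdot0+\Z^n$. The same relation shows that each vertex of the
subtree $\{|\sigma|\le L\}$ has finitely many children in that subtree. The
subtree has no infinite branch by Step~1, so it is finite by K\"onig's lemma.
\end{proof}

\section{The degree series of a surface}\label{sec:series}

From now on $\Sigma$ is a compact Riemannian surface, possibly disconnected and
possibly with boundary. It has marked interior points $S$, and weights
satisfying \eqref{eq:weights} on each component. We define $\Lambda$ and
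noncritical vectors as before. We let $\eps_0$ be the least of $\eps_\one$ and
the numbers $\eps_{\mu_p}$.

\subsection{Kernels}
Let $K$ be $4\pi$ times the Green function of $-\Delta$. We use the Dirichlet
Green function on components with boundary and the mean-zero Green function on
closed components. Between different components $K=0$. The kernel $K$ is
symmetric, and off the diagonal it is smooth up to the boundary. In an interior
isothermal chart, and in a boundary isothermal chart onto a half-disc in
$\{\operatorname{Im}z\ge0\}$, we have respectively
\begin{equation}\label{eq:green}
 K=-2\log|z-z'|+\text{smooth},\qquad
 K=-2\log\frac{|z-z'|}{|z-\bar z'|}+\text{smooth}.
\end{equation}

Let $\Gamma$ be either empty or a smooth simple closed curve in
$\Sigma\setminus(\partial\Sigma\cup S)$. Let $\Sigma'$ be the compact surface
obtained by cutting along $\Gamma$, and let $K'$ be its kernel. Regard $K'$ as a
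kernel on $\Sigma$. It vanishes on $\Gamma$. Put
\[
 K^s=(1-s)K+sK',\qquad0\le s\le1.
\]
Then \eqref{eq:green} holds for $K^s$ in charts avoiding $\Gamma$.

Let $X$ be a smooth vector field tangent to $\partial\Sigma\cup\Gamma$, and put
$\cX K^s=(X_y+X_{y'})K^s(y,y')$. Uniformly in $s$, on each component we have
almost everywhere
\begin{equation}\label{eq:kernel}
 |K^s|\le C+2|\log\dist(y,y')|,\qquad
 |\nabla K^s|\le\frac C{\dist(y,y')},\qquad
 |\cX K^s|\le C\|X\|_{C^1}.
\end{equation}
These bounds follow from \eqref{eq:green} on $\Sigma$ and on $\Sigma'$, since
cutting does not decrease distances. For the last bound, write $X$ as a complex
function in the chart. Then
\[
 \cX\log|z-z'|=\operatorname{Re}\frac{X(z)-X(z')}{z-z'},\qquad
 \cX\log|z-\bar z'|=\operatorname{Re}\frac{X(z)-\overline{X(z')}}{z-\bar z'}.
\]
The first quotient is bounded. So is the second, because $X$ is real on the real
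axis and both $|z-z'|$ and $\operatorname{Im}z'$ are at most $|z-\bar z'|$.

\subsection{Compactness}
Fix $q>1$ with all $h_i\in L^q(\Sigma)$, and put $\cE=L^q(\Sigma)^n$. The
integral operators $K^s$ are compact from $L^q(\Sigma)$ to $C(\Sigma)$. We
consider solutions $f\in\cE$ of
\begin{equation}\label{eq:general}
 f_i=\lambda_ih_ie^{u_i},\qquad u_i=\sum_ja_{ij}K^sf_j+\varphi_i,
\end{equation}
with constants $\lambda_i>0$ and Lipschitz functions $\varphi_i$. We call
$\int f\in\R^n$ the \emph{mass} of $f$. Lipschitz norms include the supremum
norm.

Let $X$ be as above, and suppose that it vanishes on $S$. Then $X\log h_i$ is
bounded. As in Lemma~\ref{lem:poho}, the identities $\int\dv(f_iX)=0$ give
\begin{equation}\label{eq:stat}
 \sum_i\kappa_i\int(\dv X+X\log h_i+X\varphi_i)f_i
 +\frac12\sum_{i,j}\kappa_ia_{ij}\iint\cX K^s(y,y')f_i(y)f_j(y')=0 .
\end{equation}

\begin{proposition}\label{prop:compact}
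Let $f^k$ solve \eqref{eq:general} with data $s_k,\lambda^k,\varphi^k$, where
$\varphi^k$ is bounded in the Lipschitz norm and $\int f^k\to r^*$. Along a
subsequence, $f^k$ converges weakly to a measure $\eta$, and
$\lambda^k\to\lambda^*\in[0,\infty)^n$. Moreover:
\begin{enumerate}
\item[(a)] Every atom of $|\eta|$ has mass at least $\eps_0$. If there is no
atom, then $f^k$ is bounded in $\cE$.
\item[(b)] Suppose that no atom lies on $\Gamma$, and let $m$ be the sum of the
atoms of $\eta$. Then $m\in\Lambda$, $m\le r^*$, and $m_i=r_i^*$ whenever
$\lambda_i^*=0$. If all $\lambda_i^*>0$, there is no atom.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:kernel}, $u^k$ is bounded in $L^1$. Jensen's inequality gives
$\int h_ie^{u_i^k}\ge c>0$, so $\lambda^k$ is bounded.

Suppose that $|\eta|\{y\}<\eps_0$. Take a small isothermal chart centred at $y$
and rescale it to the unit disc. In a boundary chart, extend the densities by
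zero. By \eqref{eq:kernel}, $|u_i^k|\le C+a_*V^k$ on $B_{1/2}$, with $V^k$ as in
Lemma~\ref{lem:BM}(a). That lemma shows that $u^k$ is bounded near $y$. This
proves (a). It also shows that $\eta_i$ is purely atomic if $\lambda_i^*=0$.

Next let $y\in\partial\Sigma$. In a boundary chart centred at $y$, use
\eqref{eq:stat} with $X=\zeta(|z|/t)z$. This field is tangent to the boundary,
and it is bounded in $C^1$ independently of $t$. On the half-disc $B_t^+$ we
have $\dv X=2+O(t)$. On $B_t^+\times B_t^+$ we have $\cX K^s=O(t)$, because the
singular term in the second formula of \eqref{eq:green} is invariant under
dilations. Estimating the other regions by \eqref{eq:kernel}, as in
Lemma~\ref{lem:poho}, we get
\[
 \sum_i\kappa_i\int_{B_t^+}f_i^k
 \le C\Bigl(t+T^{-1}+\int_{B_{Tt}^+\setminus B_t^+}|f^k|\Bigr).
\]
Letting $k\to\infty$, $t\to0$, $T\to\infty$ shows that $y$ is not an atom.

Under the hypothesis of (b), each atom $\sigma\ne0$ therefore lies at an
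interior point $y\notin\Gamma$. Put $\mu=\mu_y$ if $y\in S$, and $\mu=\one$
otherwise. Restrict the measures $f^k\,dV$ to a chart centred at $y$. By
\eqref{eq:green}, a subsequence is a $\mu$-sequence on a smaller disc, with
$\psi_i^k-\log\lambda_i^k$ bounded. So $\sigma\in\cL_\mu$, and $m\in\Lambda$ by
Theorem~\ref{thm:quant}. Finally, $P_\mu(\sigma)=0$ forces $\nu_i(\sigma)<0$ for
some $i$. Lemmas~\ref{lem:limit} and \ref{lem:annulus}(c) then give
$\lambda_i^*=0$.
\end{proof}

\subsection{The degree}
Let $\Phi$ be a completely continuous map of $\cE$, and let $\mathcal U$ be
open. Suppose that the fixed points in $\overline{\mathcal U}$ are bounded and
avoid $\partial\mathcal U$. We write $\ind(\Phi,\mathcal U)$ for the
Leray--Schauder degree of $I-\Phi$ on the intersection of $\mathcal U$ with a
large ball. We use the additivity, excision, homotopy, product and commutativity
properties of this fixed point index \cite[\S12]{GD}.

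A \emph{perturbation} is a bounded linear map
$D:L^1(\Sigma)^n\to\mathrm{Lip}(\Sigma)^n$. Given $D$ and $s$, put
$u_i=\sum_ja_{ij}K^sf_j+(Df)_i$. For $r\in(0,\infty)^n$, define completely
continuous maps of $\cE$ by
\begin{align*}
 \Phi_{r,\lambda}(f)_i
 &=\min\Bigl\{\lambda,\frac{r_i}{\int h_ie^{u_i}}\Bigr\}h_ie^{u_i}
 &&(0<\lambda\le\infty),\\
 \Psi_\lambda(f)_i&=\lambda h_ie^{u_i}&&(0<\lambda<\infty).
\end{align*}
Their fixed points solve \eqref{eq:general}. In the rest of this section
$\Gamma=\varnothing$, so $K^s=K$.

\begin{lemma}\label{lem:degree}
If $r$ is noncritical, then $d_\Sigma(r)=\ind(\Phi_{r,\lambda},\cE)$ is defined.
It is independent of $\lambda$, of $D$, and of the weights satisfying
\eqref{eq:weights}.
\end{lemma}

\begin{proof}
Interpolate linearly in $1/\lambda$, $D$ and $\log h_i$. The change of weights
can be absorbed in $\varphi$. All fixed points have mass at most $r$. If they
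were unbounded along the homotopy, Proposition~\ref{prop:compact} would give a
sequence with some $\lambda_i^*=0$. Since $\lambda$ is bounded below along the
homotopy, the minimum defining $\lambda_i^k$ is eventually its second entry. So
$\int f_i^k=r_i$. We obtain $m\in\Lambda$ with $m\le r$ and $m_i=r_i$, a
contradiction.
\end{proof}

Take $\Sigma=M$, $D=0$ and $\rho=4\pi r$. Then $\Phi_{r,\infty}$ is the
composition of the compact linear map $f\mapsto u$ with
$u\mapsto(r_ih_ie^{u_i}/\int h_ie^{u_i})_i$. The composition in the other order
is the fixed point map of \eqref{eq:toda}. So the solutions of \eqref{eq:toda}
are bounded, and commutativity of the index gives
\begin{equation}\label{eq:same}
 d(4\pi r)=d_M(r).
\end{equation}
By the Moser--Trudinger inequality, this argument also applies when $u$ is taken
in $H^1$.

We shall use the following observation:
\begin{equation}\label{eq:unique}
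 \text{if a series satisfies }\sum_{m<r}c(m)=0
 \text{ for a dense set of }r\in(0,\infty)^n,\text{ then }c=0.
\end{equation}
Otherwise take $m$ in the support with $|m|$ minimal. For $r>m$ close to $m$,
the sum is $c(m)\ne0$.

\begin{proposition}\label{prop:series}
There is a unique series $\cZ_\Sigma=\sum_mc(m)x^m$ such that
$d_\Sigma(r)=\sum_{m<r}c(m)$ for all noncritical $r$. It has the following
properties.
\begin{enumerate}
\item[(a)] Fix any weights and any $D$. If $c(m)\ne0$, there are $\lambda_k\to0$
and fixed points $f^k$ of $\Psi_{\lambda_k}$ with $\int f^k\to m$.
\item[(b)] $c(0)=1$.
\item[(c)] $\cZ_{\Sigma_1\sqcup\Sigma_2}=\cZ_{\Sigma_1}\cZ_{\Sigma_2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{eq:unique}. Fix the weights and $D$. Let
$O\subset\R^n$ be bounded and open with $\partial O\cap\Lambda=\varnothing$, and
put $\cE(O)=\{f:\int f\in O\}$. Consider the fixed points of $\Psi_\lambda$ with
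mass in $\overline O$. By Proposition~\ref{prop:compact}, they are bounded while
$\lambda$ stays away from $0$. By the same proposition, as $\lambda\to0$ their
masses accumulate only at points of $\Lambda$. Hence
$\iota(O)=\ind(\Psi_\lambda,\cE(O))$ is defined and constant for small
$\lambda$.

For $m\in\Lambda$, let $c(m)$ be the value of $\iota$ on a small ball about $m$,
and let $c=0$ off $\Lambda$. By excision and additivity, $c(m)$ is independent
of the small ball, and $\iota(O)=\sum_{m\in O}c(m)$. These coefficients satisfy
(a), since a nonzero index gives a fixed point.

Let $r$ be noncritical and $O=\prod_i(-1,r_i)$, so that
$\partial O\cap\Lambda=\varnothing$. Fixed points of $\Phi_{r,\lambda}$ have
mass at most $r$ and satisfy $\lambda_i\le\lambda$. As $\lambda\to0$, their
masses accumulate only in $\{m\in\Lambda:m\le r\}\subset O$. So for small
$\lambda$ they all lie in the open set
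\[
 \Bigl\{f\in\cE(O):\lambda\int h_ie^{u_i}<r_i\text{ for all }i\Bigr\}.
\]
This set also contains all fixed points of $\Psi_\lambda$ in $\cE(O)$, and the
two maps agree on it. Thus $d_\Sigma(r)=\iota(O)=\sum_{m<r}c(m)$. By uniqueness,
$c$ does not depend on the weights or on $D$.

For (b), take $|r|<\eps_0$. Then $0$ is the only $m\in\Lambda$ with $m\le r$. By
Proposition~\ref{prop:compact}(a), the fixed points of $t\Phi_{r,\infty}$ are
bounded for $0\le t\le1$. So $c(0)=d_\Sigma(r)=1$.

For (c), take $D=0$. Then $\Psi_\lambda$ is the product of the maps for
$\Sigma_1$ and $\Sigma_2$, and $\Lambda=\Lambda_1+\Lambda_2$. For small
$\lambda$, a fixed point with total mass in a small ball about $m$ has its two
masses near one of the finitely many pairs
$(m^1,m^2)\in\Lambda_1\times\Lambda_2$ with $m^1+m^2=m$. Additivity and the
product property give $c(m)=\sum c_1(m^1)c_2(m^2)$, summed over these pairs.
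\end{proof}

\section{Cutting along a curve}

\begin{proposition}\label{prop:cut}
Let $\Sigma'$ be obtained by cutting $\Sigma$ along a smooth simple closed curve
$\Gamma\subset\Sigma\setminus(\partial\Sigma\cup S)$. Then
$\cZ_{\Sigma'}=\cZ_\Sigma$.
\end{proposition}

\begin{proof}
The two surfaces have the same space $\cE$ and the same set $\Lambda$. Fix a
noncritical $r$. It suffices to show that $d_{\Sigma'}(r)=d_\Sigma(r)$.

Choose a tubular neighbourhood of $\Gamma$ that avoids $\partial\Sigma\cup S$.
It has coordinates $(\theta,t)\in\R\times(-1,1)$, with
$(\theta,t)\sim(\theta+1,\pm t)$ and $\Gamma=\{t=0\}$. The minus sign occurs if
$\Gamma$ is one-sided. Let $\zeta\in C_c^\infty(-1,1)$ be even, with
$0\le\zeta\le1$ and $\zeta(0)=1$. We regard $\zeta=\zeta(t)$ as a function on
$\Sigma$. Put $X=\zeta\partial_\theta$, and note that $X\zeta=0$.

For $T>0$, choose a smooth $1$-periodic function $\beta$ with $\beta'\ge-1$ and
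$\beta'(0)=T$. Define a perturbation, with all components equal, by
\[
 (Df)_i(y)=\zeta(y)\int\beta\bigl(\theta(y)-\theta(y')\bigr)\tilde f(y')\,dV(y'),
 \qquad\tilde f=\zeta^2\sum_j\kappa_jf_j .
\]
It is a perturbation on both $\Sigma$ and $\Sigma'$. Let $\Phi^s$ be the map
$\Phi_{r,\infty}$ built from $K^s$ and $D$. By Lemma~\ref{lem:degree}, applied
to each surface,
\[
 \ind(\Phi^0,\cE)=d_\Sigma(r),\qquad\ind(\Phi^1,\cE)=d_{\Sigma'}(r).
\]
We show that, for a suitable $T$, the fixed points of $\Phi^s$ are bounded
uniformly in $s$.

Every fixed point has mass $r$. By \eqref{eq:stat} and \eqref{eq:kernel},
\begin{equation}\label{eq:drift}
 \iint\beta'\bigl(\theta(y)-\theta(y')\bigr)\tilde f(y)\tilde f(y')
 =\sum_i\kappa_i\int f_i\,X(Df)_i\le C_1,
\end{equation}
where $C_1$ is independent of $s$ and of $\beta$. Put
$C_2=(\sum_i\kappa_ir_i)^2$ and $\kappa_*=\min_i\kappa_i$. Recall that $\eps_0$
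depends only on $A$ and the $\mu_p$. We may therefore fix $T$, and then $\beta$,
so that
\[
 (T+1)(\kappa_*\eps_0)^2>C_1+C_2 .
\]

Apply Proposition~\ref{prop:compact} to any sequence of fixed points $f^k$ of
$\Phi^{s_k}$. An atom on $\Gamma$ would have mass at least $\eps_0$. Since
$\beta'+1\ge0$, the limit of the left side of \eqref{eq:drift} would then be at
least $(T+1)(\kappa_*\eps_0)^2-C_2>C_1$. So there is no atom on $\Gamma$, and
Proposition~\ref{prop:compact}(b) applies. Since $r$ is noncritical, all
$\lambda_i^*$ are positive. Hence there is no atom at all, and a subsequence of
$f^k$ is bounded. This proves the uniform bound, and homotopy invariance
finishes the proof.
\end{proof}

\section{The disc}

\begin{proposition}\label{prop:disc}
If $\Sigma$ is a disc with one marked point $p$, then $\cZ_\Sigma=N_{\mu_p}$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_p$ and $\cZ_\Sigma=\sum c(m)x^m$, with $c$ extended by zero to
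$\R^n$. There is a conformal diffeomorphism, smooth up to the boundary, from
$\Sigma$ onto $\overline B_1$ that sends $p$ to $0$. It preserves the Dirichlet
Green function, and the change of area element can be absorbed in the weights.
By Lemma~\ref{lem:degree}, we may therefore assume that $\Sigma=\overline B_1$
and $h_i=|z|^{2\mu_i-2}$.

\emph{Step 1: a perturbation that forces radial symmetry.} Let $g_1,g_2,\dots$
be the monomials in $\operatorname{Re}z$ and $\operatorname{Im}z$, normalized in
$C^1(\overline B_1)$. With $\theta=\arg z$, put
\[
 (Df)_i=\sum_l2^{-l}g_l\int f_i\,\partial_\theta g_l .
\]
Let $f$ solve \eqref{eq:general} with $\varphi=Df$. Use \eqref{eq:stat} with
$X=\partial_\theta$. Here $\dv X$, $X\log h_i$ and $\cX K$ vanish, so
\[
 \sum_i\kappa_i\sum_l2^{-l}\Bigl(\int f_i\,\partial_\theta g_l\Bigr)^2=0 .
\]
Thus $Df=0$. Since polynomials are dense in $C^1$, every $f_i$ is radial.

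\emph{Step 2: the radial identity.} Put $m(t)=\int_{B_t}f$ and
$y_i(t)=2\pi t^2f_i(t)=tm_i'(t)$. Since $tu_i'=-2(Am)_i$, we have
$ty_i'=2\nu_i(m)y_i$. By \eqref{eq:expand}, $P(m(t))-\sum_i\kappa_iy_i(t)$ has
derivative zero. It tends to zero as $t\to0$. At $t=1$ we have $f_i=\lambda_i$,
so
\[
 P\Bigl(\int f\Bigr)=2\pi\sum_i\kappa_i\lambda_i>0 .
\]
By Proposition~\ref{prop:series}(a), $c$ is therefore supported on the quadric
$\{P=0\}$. Also, $\Phi_{r,\infty}$ has no fixed point if $P(r)\le0$. So
$d_\Sigma(r)=0$ for all such noncritical $r$.

\emph{Step 3: antisymmetry.} Fix $i$, and write $\hat m$ for the coordinates of
$m$ other than $m_i$. If $\hat m$ stays bounded and $m_i\to\infty$, then
$P(m)\to-\infty$. Hence the sums
\[
 \hat c(\hat m)=\sum_{m_i}c(m_i,\hat m)
\]
are finite, and $\hat c$ has locally finite support. Choose each $r_j$ outside
the countable set $\{m_j:m\in\Lambda\}$, with $r_i$ large in terms of $\hat r$.
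Step~2 gives
\[
 \sum_{\hat m<\hat r}\hat c(\hat m)=d_\Sigma(r)=0 .
\]
By \eqref{eq:unique} in $n-1$ variables, $\hat c=0$. (For $n=1$ the display says
this directly.) So $c$ sums to zero on every line parallel to $\alpha_i$.

By \eqref{eq:expand}, $P(m+t\alpha_i)=P(m)+2\kappa_it(\nu_i(m)-t)$. Thus
$P(s_i\cdot m)=P(m)$. If $P(m)=0$, the line $m+\R\alpha_i$ meets the quadric
exactly in $\{m,s_i\cdot m\}$. It follows that
\begin{equation}\label{eq:anti}
 c(s_i\cdot m)=-c(m)\qquad\text{for all }m\in\R^n.
\end{equation}
This includes the case $s_i\cdot m=m$, in which $c(m)=0$.

\emph{Step 4: a single orbit.} By \eqref{eq:anti}, the support of $c$ is a union
of $W$-orbits. It is a locally finite subset of $[0,\infty)^n$, so each of these
orbits contains a point $m$ with $|m|$ minimal. Since
$|s_i\cdot m|=|m|+\nu_i(m)$, this point has $\nu(m)\ge0$. Then
\[
 0=P(m)=\sum_i\kappa_im_i\bigl(\mu_i+\nu_i(m)\bigr)
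\]
forces $m=0$. Since $c(0)=1$, the support is $W\cdot0$, and \eqref{eq:anti}
gives $c(w\cdot0)=\sgn(w)$.
\end{proof}

\section{Proofs of the degree formulas}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The a priori bound was proved together with \eqref{eq:same}. It remains to
compute $\cZ_M$. We use Propositions~\ref{prop:series}(c), \ref{prop:cut} and
\ref{prop:disc} throughout.

Marking a point with $\mu=\one$ changes nothing. So an unmarked disc, with any
metric, has series $R$. An unmarked sphere, with any metric, can be cut into two
discs, so it has series $R^2$.

Let $\Sigma$ be an unmarked sphere with $l\ge0$ holes. Attach $l$ discs and
extend the metric smoothly. Cutting the discs off again gives
$R^2=\cZ_\Sigma R^l$. Since $R$ is invertible,
$\cZ_\Sigma=R^{2-l}=R^{\chi(\Sigma)}$.

Any compact connected surface becomes a sphere with holes after cutting along
finitely many disjoint simple closed curves, one for each handle or crosscap.
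These cuts preserve the Euler characteristic. So $\cZ_\Sigma=R^{\chi(\Sigma)}$
for every unmarked connected $\Sigma$.

Finally, cut $M$ along a small circle about each point of $S$. This leaves $|S|$
marked discs and an unmarked surface of Euler characteristic $\chi(M)-|S|$.
Hence
\[
 \cZ_M=R^{\chi(M)-|S|}\prod_{p\in S}N_{\mu_p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
By Theorem~\ref{thm:quant}, $\Lambda=\N_0^n$. So $\rho/4\pi$ is noncritical if
no $\rho_i$ lies in $4\pi\N$, and $d_k=\sum_{m\le k}c(m)$. The Weyl--Kac
character formula \cite[Theorem~10.4]{Kac} states that
$N_{\gamma+\one}=R\ch_\gamma$ for $\gamma\in\N_0^n$. This gives the generating
function. If $\chi(M)\le0$, then $R^{\chi(M)}\prod_p\ch_{\gamma_p}$ has
nonnegative coefficients and constant term $1$. So $d_k\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
The system is \eqref{eq:toda} with $h_i=\exp(-\sum_p\gamma_{p,i}K(\cdot,p))$ and
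$\rho=4\pi r$, where $r=A^{-1}\sum_p\gamma_p$. Put
$k=\sum_{p,j}j\gamma_{p,j}$. Since $(A^{-1})_{ij}=\min(i,j)-ij/N$, we have
$r_i\equiv-ik/N$ modulo $\Z$. So no $r_i$ is an integer.

The highest weight of $V=\bigotimes_pL(\gamma_p)$ is $\sum_ir_i\alpha_i$. By
Corollary~\ref{cor:int} with $\chi(M)=0$, the degree counts, with multiplicity,
the weights of $V$ whose coefficients on all the $\alpha_i$ are positive. Write
a weight as $(\xi_1,\dots,\xi_N)$ with $\sum_j\xi_j=0$. Its coefficient on
$\alpha_i$ is $\xi_1+\dots+\xi_i$, which is congruent to $-ik/N$ modulo $\Z$.
These partial sums are therefore distinct for $0\le i<N$.

As in the classical cycle lemma, exactly one of the $N$ cyclic rotations of
$(\xi_1,\dots,\xi_N)$ has positive partial sums for all $1\le i<N$. It is the
rotation that starts just after the smallest partial sum. Rotations lie in $W$,
so they preserve multiplicities. Hence the degree is $(\dim V)/N$.
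\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BJMR} L. Battaglia, A. Jevnikar, A. Malchiodi, D. Ruiz, A general
existence result for the Toda system on compact surfaces, Adv. Math. 285 (2015),
937--979.

\bibitem{BM} H. Brezis, F. Merle, Uniform estimates and blow-up behavior for
solutions of $-\Delta u=V(x)e^u$ in two dimensions, Comm. Partial Differential
Equations 16 (1991), 1223--1253.

\bibitem{BtD} T. Br\"ocker, T. tom Dieck, \emph{Representations of Compact Lie
Groups}, Graduate Texts in Mathematics 98, Springer, 1985.

\bibitem{CL03} C.-C. Chen, C.-S. Lin, Topological degree for a mean field
equation on Riemann surfaces, Comm. Pure Appl. Math. 56 (2003), 1667--1727.

\bibitem{CL15} C.-C. Chen, C.-S. Lin, Mean field equation of Liouville type with
singular data: topological degree, Comm. Pure Appl. Math. 68 (2015), 887--947.

\bibitem{CNY} L. Cui, Z. Nie, W. Yang, Affine Toda system of $\mathbf A$ and
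$\mathbf C^t$ type: compactness and affine Weyl group, arXiv:2305.01221.

\bibitem{CWYZ} L. Cui, J. Wei, W. Yang, L. Zhang, The blow-up analysis on
$\mathbf B_2^{(1)}$ affine Toda system: local mass and affine Weyl group,
arXiv:2206.10409.

\bibitem{Da} E. N. Dancer, A new degree for $S^1$-invariant gradient mappings
and applications, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985),
329--370.

\bibitem{GD} A. Granas, J. Dugundji, \emph{Fixed Point Theory}, Springer, 2003.

\bibitem{HWZ} Z. Hu, H. Wang, L. Zhang, Degree formulas for singular Toda
systems of Keller--Segel type on Riemann surfaces with boundary,
arXiv:2612.00743.

\bibitem{JWY} A. Jevnikar, J. Wei, W. Yang, On the topological degree of the
mean field equation with two parameters, arXiv:1602.03354.

\bibitem{JWYZ} J. Jost, G. Wang, D. Ye, C. Zhou, The blow up analysis of
solutions of the elliptic sinh-Gordon equation, Calc. Var. Partial Differential
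Equations 31 (2008), 263--276.

\bibitem{Kac} V. G. Kac, \emph{Infinite Dimensional Lie Algebras}, 3rd ed.,
Cambridge University Press, 1990.

\bibitem{LLWYZ1} Y. Lee, H. Li, J. Wei, W. Yang, L. Zhang, The topological
degree of the regular $SU(3)$ Toda system, arXiv:2611.20013.

\bibitem{LLWYZ2} Y. Lee, H. Li, J. Wei, W. Yang, L. Zhang, Degree counting for
singular $SU(3)$ Toda systems, arXiv:2611.40595.

\bibitem{LLWY} Y. Lee, C.-S. Lin, J. Wei, W. Yang, Degree counting and shadow
system for Toda system of rank two: one bubbling, J. Differential Equations 264
(2018), 4343--4401.

\bibitem{LLY} Y. Lee, C.-S. Lin, S. Yan, Degree counting formula for
non-symmetric Toda systems of rank two, J. Funct. Anal. 283 (2022), 109642.

\bibitem{LLYZ} Y. Lee, C.-S. Lin, W. Yang, L. Zhang, Degree counting for Toda
system with simple singularity: one point blow up, J. Differential Equations 268
(2020), 2163--2209.

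\bibitem{Li} Y. Y. Li, Harnack type inequality: the method of moving planes,
Comm. Math. Phys. 200 (1999), 421--444.

\bibitem{LS} Y. Y. Li, I. Shafrir, Blow-up analysis for solutions of
$-\Delta u=Ve^u$ in dimension two, Indiana Univ. Math. J. 43 (1994), 1255--1270.

\bibitem{LWYZ} C.-S. Lin, J. Wei, W. Yang, L. Zhang, On rank-2 Toda systems with
arbitrary singularities: local mass and new estimates, Anal. PDE 11 (2018),
873--898.

\bibitem{LYZ} C.-S. Lin, W. Yang, X. Zhong, A priori estimates of Toda systems,
I: the Lie algebras of $A_n$, $B_n$, $C_n$ and $G_2$, J. Differential Geom. 114
(2020), 337--391.

\bibitem{Nie} Z. Nie, Analysis of blowup masses in constant-coefficient Toda
systems: $W$-invariants and Weyl orbits, arXiv:2610.38905.

\bibitem{OS} H. Ohtsuka, T. Suzuki, Mean field equation for the equilibrium
turbulence and a related functional inequality, Adv. Differential Equations 11
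(2006), 281--304.

\bibitem{SWX} Y. Shi, C. Wei, B. Xu, Reduced solutions of Toda systems for
arbitrary complex simple Lie algebras, arXiv:2609.36897.

\end{thebibliography}
\end{document}
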